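\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\hypersetup{hidelinks}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\pE}{\operatorname{\widetilde{\mathbb E}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\score}{\operatorname{sc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cF}{\mathcal F}
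\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\bB}{\mathbf B}

\title{Near-Linear Bipartite Holes in Colorable Graphs\\ from Multiscale Feature Certificates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\eps>0$, we give a randomized quasi-polynomial-time algorithm that takes an $n$-vertex graph with an independent set of size $\kappa n\ge\eps n$ and finds disjoint sets of sizes $n^{1-\eps}$ and $(\kappa-\eps)n$ with no edge between them. It likewise finds a balanced biclique of size $n^{1-\eps}$ in any graph that has one of linear size. This is the two-set form of the question whether $k$-colorable graphs can be colored efficiently with $n^\eps$ colors. The coloring question itself is not settled here. For $3$-colorable graphs, we find $n^{1-\eps}$ vertices that either are independent or have at most $\eps n$ neighbors.

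The algorithm rests on a geometric theorem. If $n$ unit vectors have average squared inner product at most $1/\operatorname{polylog} n$, then some $n^{1-\eps}$ of them are all nearly orthogonal to the same $(1-\eps)n$ others. The theorem is false in dimension $O(\log n)$. Its proof uses no Gaussian projection. We follow random walks for $O(\log\log n)$ steps to extract small sets that are nearly preserved across edges, and we round with random marks placed on these sets at many scales.
\end{abstract}

\section{Introduction}\label{sec:intro}

A graph that can be colored with a fixed number $k$ of colors has an independent set containing a constant fraction of its vertices. This paper asks how much of that structure an efficient algorithm can recover. Using a constant number of colors is NP-hard already for $k=3$~\cite{OAI26}. The central algorithmic question is whether $n^\eps$ colors can be reached for every $\eps>0$, which amounts to finding independent sets of size $n^{1-\eps}$.

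For $k=3$ there is a long sequence of fixed exponents. The combinatorial line begins with Wigderson~\cite{Wig83} and Blum~\cite{Blu94} and continues to the dense-graph routine of Kawarabayashi, Thorup, and Yoneda~\cite{KTY24}. The semidefinite line begins with the Gaussian rounding of Karger, Motwani, and Sudan~\cite{KMS98}. Arora, Chlamt\'a\v{c}, and Charikar~\cite{ACC06} and Bansal, Huang, and Lee~\cite{BHL26} refined it by examining second and third neighborhoods. Narang and Tang~\cite{NT26} carried the analysis along walks of any fixed length and obtained the exponent $0.17506$; see also~\cite{MM26,Ana26}. The best published exponent is $0.1537$, due to Deguchi, Kawarabayashi, Yoneda, and Yoneda~\cite{DKYY26}.

A \emph{hole} in a graph is a pair $(S,T)$ of vertex sets with no edge between them. In a bipartite graph we require $S$ and $T$ to lie on opposite sides, so a hole is a biclique of the bipartite complement. Halving an independent set gives a hole. Hence an $n^\eps$-coloring algorithm must in particular find holes with about $n^{1-\eps}$ vertices on each side. Published algorithms stop at a fixed exponent for this problem too. Given an independent set or a balanced hole of size $n/t$, the polynomial-time algorithms of Alon and Kahale~\cite{AK98} and Manurangsi~\cite{Man26} find one of size $n^{\Omega(1/t)}$. Our main result brings the exponent for holes arbitrarily close to $1$ in quasi-polynomial time.

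\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2)$ there are a constant $C$ and a randomized algorithm running in time $\exp((\log n)^C)$ with the following guarantee. Let the input be a bipartite graph with $n$ vertices on each side, $n$ sufficiently large, that has a hole $(A,B)$ with $|A|\ge\eps n$. Then with high probability the algorithm outputs a hole $(S,T)$ with
\[
|S|\ge n^{1-\eps}\qquad\text{and}\qquad |T|\ge |B|-\eps n .
\]
\end{theorem}

The theorem and its proof have the following consequences for coloring.

\begin{corollary}\label{cor:coloring}
For every $\eps\in(0,1/2)$ there is a constant $C$ such that the following hold for every graph $G$ on a sufficiently large number $n$ of vertices.
\begin{enumerate}[(i)]
\item If $G$ has an independent set of size $\kappa n\ge\eps n$, then in randomized time $\exp((\log n)^C)$ one can find a hole of disjoint sets with $|S|\ge n^{1-\eps}$ and $|T|\ge(\kappa-\eps)n$.
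\item If $G$ is $3$-colorable, then in the same time one can find a set $S$ with $|S|\ge n^{1-\eps}$ that either is independent or satisfies $|N(S)|\le\eps n$.
\item If every two disjoint sets of at least $n^{1-\eps}$ vertices are joined by an edge, then for every $k\le1/\eps$ the degree-$(\log n)^C$ sum-of-squares relaxation of $k$-colorability of $G$ is infeasible.
\end{enumerate}
\end{corollary}

Part (ii) reaches the independent set size $n^{1-\eps}$ on every $3$-colorable graph in which all sets of that size have more than $\eps n$ neighbors. Earlier results on expanding inputs, such as those of Bafna, Hsieh, and Kothari~\cite{BHK24}, assume a spectral gap or a sum-of-squares certificate of expansion. Part (ii) assumes neither. Part (iii) covers the Frankl--R\"odl type graphs that give polynomial integrality gaps for vector coloring~\cite{KMS98}. The sum-of-squares refutation of such graphs in~\cite{KOTZ14} uses the product structure of the cube, whereas (iii) uses only the absence of large holes. Theorem~\ref{thm:main} can also be read as an approximate test for dispersers, a problem studied by Chen~\cite{Che15}.

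\paragraph{What is not proved.} We fall short of $n^\eps$-coloring, and we do not improve the polynomial-time exponent for general $3$-colorable graphs. In a hole $(S,T)$ of a graph, the set $S\cap T$ is independent, but our rounding gives no lower bound on its size.

\paragraph{Notation.} Logarithms are natural and $\lambda:=\log n$. The sets $L$ and $R$ have $n$ elements each, and $N(S)$ is the set of neighbors of $S$. Constants are fixed before $n$, which is always assumed sufficiently large. For a matrix $P$ we write $P(x,T):=\sum_{y\in T}P(x,y)$. A \emph{fractional matching} is a nonnegative matrix on $L\times R$ whose row and column sums are at most $1$. Its \emph{mass} is the sum of its entries.

\subsection{The Sum-of-Squares Rounding Framework}\label{subsec:framework}

A degree-$d$ \emph{pseudo-expectation} on Boolean variables $\xi_v$ is a linear functional $\pE$ on polynomials of degree at most $d$, taken modulo $\xi_v^2=\xi_v$, with $\pE1=1$ and $\pE q^2\ge0$. It satisfies a constraint $p=0$ if $\pE[pq]=0$, and a constraint $p\ge0$ if $\pE[pq^2]\ge0$, whenever the degrees permit. The degree-$d$ relaxation of a system of constraints asks for such a functional. As is customary, we treat it as solved exactly in time $n^{O(d)}$.

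Conditioning on $\xi_v=0$ or $\xi_v=1$ preserves the constraints and lowers the degree by two. The covariance matrix of the variables is positive semidefinite, so it is the Gram matrix of vectors of norm at most $1$. We use the standard fact that conditioning makes these vectors nearly orthogonal on average.

\begin{lemma}[Barak, Raghavendra, and Steurer~\cite{BRS11}]\label{lem:pinning}
Let $\pE$ have degree $2r+4$ and let $V_0$ be a set of variables. One can efficiently condition on at most $r$ variables so that afterwards $\E_{v,v'\in V_0}\Cov(\xi_v,\xi_{v'})^2\le1/r$.
\end{lemma}

\begin{proof}
Conditioning on $\xi_{v'}$ lowers $\Var\xi_v$ in expectation by $\Cov(\xi_v,\xi_{v'})^2/\Var\xi_{v'}\ge4\Cov(\xi_v,\xi_{v'})^2$. So while the conclusion fails, some conditioning lowers $\E_{v\in V_0}\Var\xi_v$ by more than $4/r$. This average lies in $[0,1/4]$.
\end{proof}

On an edge $xy$, the constraint $\xi_x\xi_y=0$ gives $\Cov(\xi_x,\xi_y)=-\pE\xi_x\cdot\pE\xi_y$. After conditioning, then, typical pairs of vectors are nearly orthogonal, while edges between vertices with non-negligible marginals have constant correlation. To find a hole it suffices to find two large sets with no correlated pair between them.

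Gaussian rounding makes no use of the small average correlation. It selects the vectors whose projection on a random direction exceeds $t$, and it may need $t^2=\Omega(\log n)$ before the correlated pairs disappear. Without an assumption on the average correlation, a fixed polynomial loss is unavoidable for any method. Let $n=2^d$. By the bounded differences inequality, any two subsets of $\{\pm1\}^d$ of size at least $n^{24/25}$ contain points at Hamming distance at most $d/4$. Thus, for the unit vectors
\begin{equation}\label{eq:cube}
u_x=w_x=(x/\sqrt d)^{\otimes p},\qquad x\in\{\pm1\}^d,
\end{equation}
any two such sets contain a pair with inner product at least $2^{-p}$. The average squared inner product in this example is $O_p((\log n)^{-p})$.

\subsection{Outline of the Proof}\label{subsec:outline}

Our core result says that every such obstruction has average correlation at least $1/\operatorname{polylog}n$.

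\begin{theorem}\label{thm:geometric}
For every $\eps\in(0,1/2)$ there is a constant $C$ such that the following holds. Let $(u_x)_{x\in L}$ and $(w_y)_{y\in R}$ be vectors of norm at most $1$ with
\begin{equation}\label{eq:hypothesis}
\E_{x,x'\in L}\ip{u_x}{u_{x'}}^2\le(\log n)^{-C},
\end{equation}
and let $L_0\subseteq L$ have size at least $\eps n$. Then there are $S\subseteq L_0$ and $T\subseteq R$ such that
\[
|S|\ge n^{1-\eps},\qquad |T|\ge(1-\eps)n,\qquad |\ip{u_x}{w_y}|<\eps\quad\text{for all }x\in S,\ y\in T.
\]
These sets can be found in randomized polynomial time.
\end{theorem}

By~\eqref{eq:cube}, the constant $C$ must tend to infinity as $\eps\to0$. So a polylogarithmic bound is the right form for the hypothesis.

Two earlier results are close in spirit. The structure theorem of Arora, Rao, and Vazirani~\cite{ARV09} gives sets of linear size whose separation tends to zero with $n$. Balla, Hambardzumyan, and Tomon~\cite{BHT25} find constant submatrices of linear size when the matrix of inner products is Boolean. In Theorem~\ref{thm:geometric} the inner products are arbitrary and the two sets are nearly orthogonal.

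The proof has two parts. Let $\Gamma$ be the bipartite graph of pairs with $|\ip{u_x}{w_y}|\ge\eps$. The first part converts the vectors into a combinatorial certificate. As in~\cite{NT26}, we follow correlations along walks, but our walks have length $O(\log\log n)$. A walk on $\Gamma$ keeps an inverse polylogarithmic correlation with its starting point for that long, so by~\eqref{eq:hypothesis} it cannot have spread out completely. It must therefore stall at some step. That is, a small set $S_f$ sends a constant fraction of its weight into a set $T_f$ that is not much larger. We call $(S_f,T_f)$ a \emph{feature}. This step is a variant of the argument of Arora, Barak, and Steurer~\cite{ABS15} that many large eigenvalues force a small non-expanding set. Repeating it, we give each $x$ a short list of features, such that across every edge $xy$ outside a small vertex cover a constant fraction of them have $y\in T_f$.

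The second part rounds the features and is the main new ingredient. We mark a sparse random set of features. A vertex $x$ is lucky if many of its features are marked, which has probability at least about $n^{-\eps}$. We would like every neighbor $y$ of a lucky vertex to see unusually many marks, since a typical $y$ does not. However, $x$ may have a neighbor that keeps many of its features and avoids exactly the marked ones. We therefore let $y$ also inspect features that can be predicted from its own. Marks at one scale can still be evaded in this way, but we show that marks at many scales cannot.

Several standard devices enter this part. Predicted sets are built from greedy fingerprints, as in the container method of Kleitman and Winston~\cite{KW82}. Their interaction with the marks is controlled by sample compression~\cite{LW86} and a PAC-Bayes change of measure~\cite{McA99}. The second phase of Lemma~\ref{lem:detection} was suggested by the random spanning sets that Singer and Sudan~\cite{SS22} use to find all-zero submatrices. We compare a planted and a null distribution, as in the proof of the spread lemma in~\cite{MNSZ22}.

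\subsection{Organization of the Paper}

Section~\ref{sec:features} constructs the features. Section~\ref{sec:marks} analyzes the marks and proves Theorem~\ref{thm:geometric}, with one lemma deferred to Appendix~\ref{app:container}. Appendix~\ref{app:main} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:coloring}.

\section{Feature Certificates}\label{sec:features}

Throughout this section, $\eps$, the vectors, and the graph $\Gamma$ are as in Section~\ref{subsec:outline}. Put
\[
m:=\lfloor\lambda^2\rfloor,\qquad \rho:=\eps^4/64,\qquad \eta_0:=(\rho/16)^2,\qquad \eta:=\eta_0/3 .
\]

\begin{definition}[Feature system]\label{def:feature}
Let $\gamma\in(0,1)$ and $M\ge1$. A \emph{$(\gamma,M)$-feature} is a pair $f=(S_f,T_f)$ of nonempty sets $S_f\subseteq L$ and $T_f\subseteq R$ whose \emph{height} $h(f):=\log(n/|T_f|)$ satisfies
\[
h(f)\ge M\log\lambda\qquad\text{and}\qquad |T_f|\le e^{\gamma h(f)}|S_f|.
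\]
A \emph{$(\gamma,M)$-system} is a list $\cF$ of such features, with repetitions counted as distinct, in which $F_x:=\{f\in\cF:x\in S_f\}$ has at most $m$ members for every $x\in L$. The \emph{overlap} of a pair $(x,y)$ is the number of $f\in F_x$ with $y\in T_f$.
\end{definition}

It will matter that $\eta$ depends only on $\eps$, and not on $\gamma$ or $M$.

\subsection{A Feature from a Long Walk}

\begin{lemma}\label{lem:one-feature}
For all $\gamma\in(0,1)$ and $M\ge1$ there is $C=C(\eps,\gamma,M)$ such that \eqref{eq:hypothesis} implies the following. For every fractional matching $P$ supported on $\Gamma$ with mass at least $\eps n/8$, one can find in polynomial time a $(\gamma,M)$-feature $f$ with $P(x,T_f)\ge\eta_0$ for all $x\in S_f$.
\end{lemma}

\begin{proof}
Set
\[
\ell:=\Big\lceil\frac{32\log\lambda}{\gamma}\Big\rceil,\qquad s:=\ell\log\frac1\rho+2\log\lambda,\qquad h_0:=\max\Big\{M\log\lambda,\ \frac{32(s+1)}{\gamma}\Big\}.
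\]
All three are $O(\log\lambda)$, so we can choose $C$ with $e^{2h_0}\lambda^{-C/2}\le\rho^\ell/2$.

\emph{The walk does not spread out.} Let $\widetilde P(x,y):=P(x,y)\operatorname{sign}\ip{u_x}{w_y}$, and let $\mathsf G$ be the Gram matrix of the $u_x$. We have $\sum_{x,y}\widetilde P(x,y)\ip{u_x}{w_y}\ge\eps^2n/8$, so Cauchy--Schwarz gives
\[
\tr(\widetilde P\widetilde P^{\top}\mathsf G)=\sum_y\Big\|\sum_x\widetilde P(x,y)u_x\Big\|^2\ge\rho n .
\]
Both $\widetilde P\widetilde P^\top$ and $\mathsf G$ are positive semidefinite, and $\tr\mathsf G\le n$. Jensen's inequality in an eigenbasis of $\widetilde P\widetilde P^\top$ therefore gives $\tr((\widetilde P\widetilde P^\top)^\ell\mathsf G)\ge\rho^\ell n$. Taking absolute values of entries,
\[
\frac1n\sum_{x_0,x}(PP^\top)^\ell(x_0,x)\,|\ip{u_{x_0}}{u_x}|\ge\rho^\ell .
\]
By~\eqref{eq:hypothesis}, the pairs with $(PP^\top)^\ell(x_0,x)\le e^{2h_0}/n$ contribute at most $e^{2h_0}\lambda^{-C/2}\le\rho^\ell/2$. Hence for some $x_0$, the entries of row $x_0$ that exceed $e^{2h_0}/n$ sum to at least $\rho^\ell/2$.

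Run the walk $X_0=x_0,Y_0,X_1,\dots,Y_{\ell-1},X_\ell$ with transition matrices $P$ and $P^\top$ in turn, killing it with the leftover probability at each step. Let $p_j$ and $q_j$ be the sub-probability laws of $X_j$ and $Y_j$. Define the \emph{levels}
\[
H_j:=\log(np_j(X_j)),\qquad H_j':=\log(nq_j(Y_j)).
\]
All levels are at most $\lambda$. By the choice of $x_0$,
\begin{equation}\label{eq:survive}
\Pr[\text{the walk survives and }H_\ell>2h_0]\ge\rho^\ell/2 .
\end{equation}

\emph{Levels rarely rise.} Consider two times with positions $Z,Z'$, laws $\nu,\nu'$, and transition matrix $K$ from the earlier time to the later one. The column sums of $K$ are at most $1$. Counting killed walks as zero,
\[
\E\frac{\nu'(Z')}{\nu(Z)}\le\sum_{z,z'}K(z,z')\nu'(z')\le1 .
\]
By Markov's inequality,
\begin{equation}\label{eq:rise}
\Pr[\text{some level exceeds an earlier level by more than }s]\le(2\ell+1)^2e^{-s}\le\rho^\ell/8 .
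\end{equation}

\emph{Candidate features.} For $0\le j<\ell$ and integers $k\in[3h_0/2,\lambda]$, let
\begin{align*}
T_{j,k}&:=\{y:nq_j(y)\ge e^{(1-\gamma/4)k}\},\\
S_{j,k}&:=\{x:e^k\le np_j(x)<e^{k+1},\ P(x,T_{j,k})\ge\eta_0\}.
\end{align*}
Suppose $\Pr[X_j\in S_{j,k}]\ge e^{-s}$ for some $j,k$. Then both sets are nonempty, $|S_{j,k}|\ge ne^{-k-1-s}$, and $|T_{j,k}|\le ne^{-(1-\gamma/4)k}$. The height of the pair is thus $h\ge3k/4\ge h_0$, and
\[
|T_{j,k}|/|S_{j,k}|\le e^{\gamma k/4+s+1}\le e^{\gamma k/2}\le e^{\gamma h}.
\]
This is the required feature, and it is found by trying all $x_0,j,k$.

It remains to rule out the case that there is no such $j,k$. In that case
\begin{equation}\label{eq:visit}
\Pr[X_j\in S_{j,k}\text{ for some }j,k]\le\ell\lambda e^{-s}\le\rho^\ell/8 .
\end{equation}
Call step $j$ \emph{slow} if $k:=\lfloor H_j\rfloor\ge3h_0/2$, $X_j\notin S_{j,k}$, and $Y_j\in T_{j,k}$. Given the walk up to $X_j$, this has probability at most $\eta_0$. Therefore
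\begin{equation}\label{eq:slow}
\Pr[\text{at least }\ell/2\text{ steps are slow}]\le2^\ell\eta_0^{\ell/2}\le\rho^\ell/8 .
\end{equation}

Some walk lies in the event~\eqref{eq:survive} and outside the events \eqref{eq:rise}, \eqref{eq:visit}, and~\eqref{eq:slow}. Along it, $H_j>2h_0-s$ for all $j$, so $\lfloor H_j\rfloor\ge3h_0/2$ and $s\le\gamma H_j/32$. A slow step has $H_{j+1}\le H_j+s\le(1+\gamma/32)H_j$. Every other step has $Y_j\notin T_{j,\lfloor H_j\rfloor}$, and hence
\[
H_{j+1}\le H_j'+s\le(1-\gamma/4)H_j+s\le(1-\gamma/8)H_j .
\]
More than half of the steps are of the second kind. So $H_\ell\le\lambda e^{-\gamma\ell/32}\le1$, which contradicts $H_\ell>2h_0$.
\end{proof}

\subsection{Features for All Edges}

To pass from one fractional matching to all edges, we use the regret bound for follow-the-regularized-leader with the entropy regularizer.

\begin{fact}[See {\cite[Chapter 2]{Sha12}}]\label{fact:regret}
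Let $\mathcal P$ be a nonempty polytope of probability distributions on $N$ points, given by linear inequalities. There is a deterministic polynomial-time rule that chooses $\pi_t\in\mathcal P$ from $g_1,\dots,g_{t-1}\in[0,1]^N$ such that, for every sequence $g_1,\dots,g_m$,
\[
\sum_{t\le m}\ip{\pi_t}{g_t}\le\min_{\pi\in\mathcal P}\sum_{t\le m}\ip{\pi}{g_t}+O\big(\sqrt{m\log(2N)}\big).
\]
\end{fact}

\begin{lemma}\label{lem:system}
Under the hypothesis of Lemma~\ref{lem:one-feature}, one can find in polynomial time a $(\gamma,M)$-system and sets $L'\subseteq L$, $R'\subseteq R$ of size at most $\eps n/4$ each, such that every edge of $\Gamma$ between $L\setminus L'$ and $R\setminus R'$ has overlap at least $\eta m$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ consist of the distributions $P/(\eps n/4)$, where $P$ is a fractional matching on $\Gamma$ of mass exactly $\eps n/4$. If $\mathcal P$ is empty, take the empty system. Otherwise build the system in $m$ rounds.

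In round $t$, let $\pi_t$ be given by Fact~\ref{fact:regret}, with fractional matching $P$. While the mass of $P$ is at least $\eps n/8$, apply Lemma~\ref{lem:one-feature}, add the resulting feature $f$ to the system, and set the rows of $P$ in $S_f$ to zero. The sets $S_f$ from one round are disjoint, so each $x$ gains at most one feature per round. Together these sets contain at least $\eps n/8$ vertices. Put $g_t(x,y):=1$ if $x\in S_f$ and $y\in T_f$ for some feature $f$ of this round, and $g_t(x,y):=0$ otherwise. Then $\ip{\pi_t}{g_t}\ge\eta_0/2$.

The overlap of $(x,y)$ is $\sum_tg_t(x,y)$. By Fact~\ref{fact:regret}, every $\pi\in\mathcal P$ has average overlap at least $\eta_0m/2-O(\sqrt{m\lambda})\ge\eta m$. Consequently, whether or not $\mathcal P$ is empty, the edges of overlap less than $\eta m$ contain no matching of size at least $\eps n/4$. Take a maximal matching among these edges, and let $L'$ and $R'$ be its sets of endpoints.
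\end{proof}

\section{Rounding with Random Marks}\label{sec:marks}

The vectors play no role in the next statement.

\begin{proposition}\label{prop:rounding}
For all $\eps,\eta\in(0,1/2)$ there are $\gamma$ and $M$ such that the following holds. Given a $(\gamma,M)$-system and a set $L_1\subseteq L$ with $|L_1|\ge\eps n/2$, one can find in randomized polynomial time sets $S\subseteq L_1$ and $T\subseteq R$ with $|S|\ge n^{1-\eps}$ and $|T|\ge(1-\eps/2)n$ such that every pair in $S\times T$ has overlap less than $\eta m$.
\end{proposition}

\subsection{Motivating the Scales}\label{subsec:motivation}

This subsection is informal and is not used in the proofs. Suppose that marks are $e^b$ times more likely on the features of a lucky vertex $x$ than elsewhere. If we can pay a factor $n^{\beta}$ in probability, then $x$ receives about $\beta\lambda/b$ marks. A neighbor $y$ can notice these marks if it can name a set, not much larger than $e^{b/4}|F_x|$, that contains many of them.

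Such sets come from prediction. Knowing some features of $x$ confines $x$ to a set $Z$ of candidates, and $y$ can list all features that are common in $Z$. Each feature that this list misses shrinks $Z$ by a factor $e^{b/4}$, so at most $4\lambda/b$ features are needed. Unfortunately this exceeds the number of marks. The choice of these features therefore has enough freedom to produce a list that avoids all the marks.

Now use $J$ widely separated values of $b$, at total cost $n^{\beta J}$. We gain two factors of $J$. First, $Z$ can shrink by a total factor of only $n$ over all the scales, so a typical scale needs only about $\lambda/(bJ)$ features. Second, a feature can become unpredictable for the last time at only one scale. So at a typical scale, all but an $O(1/J)$ fraction of the relevant features are available to $y$, and choosing among the available ones reveals only $O(1/J)$ bits per choice. The freedom to avoid marks thus drops to about $\lambda/(bJ^2)$. This is far below the number of marks even when $\beta J$ is a small constant.

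\subsection{Tests and Marks}\label{subsec:tests}

Fix the constants in the following order. Put $\zeta:=\eta/10$ and $\sigma:=\eta\eps/320$. Choose an integer $J$ such that
\[
\tau:=\frac1{\zeta^2J}\le\frac{\sigma}{32},
\]
and put $\beta:=\eps/(40J)$, so that $\sigma=\beta\eta J/8$. Let $\Lambda$ be sufficiently large in terms of all these constants, and set
\[
\gamma:=\Lambda^{-2J-2},\qquad M:=\Lambda^{2J+4},\qquad \delta:=11/\Lambda .
\]
Let $\cF$ be a $(\gamma,M)$-system.

\paragraph{Scales.} For $i\ge1$ put $b_i:=\lambda\Lambda^{-2i}$ and $a_i:=\Lambda b_i$. The \emph{scales} are the elements of $I:=\{i\ge1:b_i>\Lambda^2\log\lambda\}$, and all sums over $i$ or $j$ below run over $I$. We have $|I|\le\log\lambda$ and
\begin{equation}\label{eq:geometric-sums}
\sum_{i\ge j}b_i\le2b_j,\qquad\sum_iib_i\le2\lambda/\Lambda^2,\qquad a_{i+1}=b_i/\Lambda .
\end{equation}
A feature $f$ is \emph{active} at scale $i$ if $\gamma h(f)<b_i\le h(f)/\Lambda^2$. Since $M\log\lambda\le h(f)\le\lambda$, every feature is active at exactly $J$ scales. Let $\cF_i$ be the set of features active at $i$, and let $F_{x,i}:=F_x\cap\cF_i$.

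For nonempty $Z\subseteq L$ define the \emph{closure}
\[
\cl_i(Z,s):=\{f\in\cF_i:|Z\cap S_f|\ge e^{-s}|Z|\}.
\]
Since $\sum_f|Z\cap S_f|\le m|Z|$, we have $|\cl_i(Z,s)|\le me^s$.

\paragraph{Tests.} Call $y\in R$ \emph{typical} if $\sum_{f:y\in T_f}e^{-\gamma h(f)}\le\lambda^3$. By Definition~\ref{def:feature}, $\sum_fe^{-\gamma h(f)}|T_f|\le\sum_f|S_f|\le mn$. So all but $o(n)$ vertices of $R$ are typical. For typical $y$,
\begin{equation}\label{eq:list-size}
|\{f\in\cF_i:y\in T_f\}|\le\lambda^3e^{b_i}\le e^{2b_i}.
\end{equation}

Let $Q_i$ and $Q_i'$, for $i\in I$, be finite lists of features. Let $Z_i$ be the set of $x\in L$ that lie in $S_f$ for every $f$ in $Q_1,\dots,Q_i$. Define $Z_i'$ from $Q'_1,\dots,Q'_i$ in the same way. We call the lists \emph{admissible for $y$} if all $Z_i$ and $Z_i'$ are nonempty and
\begin{enumerate}[(a)]
\item every $f\in Q_i$ has $f\in\cF_i$ and $y\in T_f$, and $\sum_ia_i|Q_i|\le\lambda$;
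\item every $f\in Q_i'$ lies in $\bigcup_{j>i}\cl_j(Z_j,a_j)$, and $\sum_ib_i|Q_i'|\le4\lambda$.
\end{enumerate}
Admissible lists define the \emph{test} $\bB=(B_i)_{i\in I}$, where
\[
B_i:=\cl_i(Z_i',b_i/4),\qquad\text{so that}\qquad|B_i|\le me^{b_i/4}.
\]
Let $\mathfrak B_y$ be the set of all tests of $y$.

\begin{lemma}\label{lem:count}
For typical $y$ we have $|\mathfrak B_y|\le n^\delta$, and $\mathfrak B_y$ can be listed in polynomial time.
\end{lemma}

\begin{proof}
There are at most $(\lambda+1)^{2|I|}=n^{o(1)}$ choices for the lengths of the lists. By~\eqref{eq:list-size} and (a), there are then at most $\exp(\sum_i2b_i|Q_i|)\le n^{2/\Lambda}$ choices for the $Q_i$. Given these, each entry of $Q_i'$ has at most $|I|me^{a_{i+1}}\le e^{2b_i/\Lambda}$ possible values. By (b), there are at most $n^{8/\Lambda}$ choices for the $Q_i'$.
\end{proof}

\paragraph{Marks.} A \emph{marking} is a sequence $\Omega=(\Omega_i)_{i\in I}$ with $\Omega_i\subseteq\cF_i$. Put
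\[
p_i:=\frac{\beta\lambda}{b_im}<1 .
\]
Under the \emph{null} law $\mathbb P_0$, each $f\in\cF_i$ belongs to $\Omega_i$ with probability $p_ie^{-b_i}$, independently for all pairs $(i,f)$. The \emph{planted} law $\mathbb P_x$ is the same, except that the probability is $p_i$ for $f\in F_{x,i}$. The \emph{score} of a sequence $\bB$ of sets of features is
\[
\score(\bB):=\sum_ib_i|\Omega_i\cap B_i|.
\]
The operations $\bB\cap F_x$ and $\bB\setminus F_x$ are taken term by term, and $\score(F_x):=\sum_ib_i|\Omega_i\cap F_{x,i}|$. Directly from the definitions,
\begin{equation}\label{eq:planting}
\mathbb P_x(\Omega)\le e^{\score(F_x)}\,\mathbb P_0(\Omega),\qquad\E_{\Omega\sim\mathbb P_x}\score(F_x)\le\beta J\lambda=\eps\lambda/40 .
\end{equation}

The next lemma is the heart of the rounding. It says that no neighbor of a planted vertex can evade the marks.

\begin{lemma}[Detection]\label{lem:detection}
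Fix $x\in L$ and let $\Omega\sim\mathbb P_x$. With probability at least $1-2e^{-\Lambda}$, every $y$ whose overlap with $x$ is at least $\eta m$ has a test $\bB\in\mathfrak B_y$ with $\score(\bB)\ge\sigma\lambda$.
\end{lemma}

\begin{proof}
Write $m_i:=|F_{x,i}|$, so that $\sum_im_i\le Jm$. For $y$ as in the statement, let $\cW_i:=\{f\in F_{x,i}:y\in T_f\}$. Then $\sum_i|\cW_i|\ge\eta Jm$. We construct admissible lists for $y$ by a random procedure that does not look at $\Omega$.

\emph{Phase 1.} Start with $Z=L$ and treat the scales in increasing order. At scale $i$, while the set $U:=\cW_i\setminus\cl_i(Z,a_i)$ has more than $\zeta m_i$ elements, choose $f\in U$ uniformly, append it to $Q_i$, and replace $Z$ by $Z\cap S_f$. The set $Z$ always contains $x$, and each choice shrinks it by a factor of at least $e^{a_i}$. So (a) holds. Define
\[
\cC_i:=F_{x,i}\cap\cl_i(Z_i,a_i),\qquad\cE_i:=\cC_i\setminus\bigcup_{j>i}\cC_j .
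\]
The stopping rule gives $|\cC_i|\ge|\cW_i|-\zeta m_i$. The sets $\cE_i$ are disjoint subsets of $F_x$, so $\sum_i|\cE_i|\le m$. Call scale $i$ \emph{good} if $|\cE_i|\le m_i/(\zeta J)$, and \emph{bad} otherwise. Then $\sum_{i\text{ bad}}m_i\le\zeta Jm$.

\emph{Phase 2.} Start with $Z'=L$ and treat the good scales in increasing order, leaving $Q_i'$ empty at bad scales. At a good scale $i$, while the set $U:=\cC_i\setminus\cl_i(Z',b_i/4)$ has more than $\zeta m_i$ elements, choose $f\in U\setminus\cE_i$ uniformly, append it to $Q_i'$, and replace $Z'$ by $Z'\cap S_f$. The choice is possible because
\begin{equation}\label{eq:available}
|\cE_i|\le\tau|U|\qquad\text{and}\qquad\tau\le1/2 .
\end{equation}
The chosen $f$ lies in $\cC_j$ for some $j>i$. Also $Z'$ always contains $x$, and each choice shrinks it by a factor of at least $e^{b_i/4}$. So (b) holds, and the lists define a test $\bB\in\mathfrak B_y$.

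Let $\cD_i:=\cC_i\cap B_i$ at good scales and $\cD_i:=\varnothing$ at bad scales. At a good scale, $|\cD_i|\ge|\cW_i|-2\zeta m_i$. Hence every outcome satisfies
\begin{equation}\label{eq:D-large}
\sum_i|\cD_i|\ge\eta Jm-3\zeta Jm\ge\eta Jm/2 .
\end{equation}

\emph{A reference law that does not depend on $y$.} Let the \emph{record} $\omega_i$ consist of the lists $Q_j,Q_j'$ and the labels good or bad, for all $j\le i$. Together with $x$, it determines $\cC_1,\dots,\cC_i$, the sets $U$ met in Phase 2 up to scale $i$, and $\cD_i$.

Define a law $\pi_i$ on records as follows. Generate each $Q_j$ by appending uniform elements of $F_{x,j}$, tossing a fair coin before each one to decide whether to stop. (If $m_j=0$, leave $Q_j$ empty.) Choose each label by a fair coin. Then run Phase 2 up to scale $i$ with these labels, choosing $f$ uniformly from all of $U$. This law depends only on $x$.

In the true procedure, each entry of $Q_j$ is chosen with probability at most $1/(\zeta m_j)$. Given the whole outcome of Phase 1, each entry of $Q_j'$ is chosen with probability at most $1/((1-\tau)|U|)\le e^{2\tau}/|U|$, by~\eqref{eq:available}. Therefore the probability of any record under the true procedure satisfies
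\begin{equation}\label{eq:change}
\Pr[\omega_i]\le e^{\kappa_i}\pi_i(\omega_i),\qquad\text{where}\quad\kappa_i:=\sum_{j\le i}\Big(|Q_j|\log\frac2\zeta+2+2\tau|Q_j'|\Big).
\end{equation}

\emph{The marks.} For a fixed set $\cD\subseteq F_{x,i}$, the count $|\Omega_i\cap\cD|$ is binomial with parameters $|\cD|$ and $p_i$. So $\E\exp(-|\Omega_i\cap\cD|)\le\exp(-p_i|\cD|/2)$. By Markov's inequality, with probability at least $1-\sum_ie^{-\Lambda i}\ge1-2e^{-\Lambda}$ we have
\begin{equation}\label{eq:good-marks}
\sum_{\omega_i}\pi_i(\omega_i)\exp\big(p_i|\cD_i|/2-|\Omega_i\cap\cD_i|\big)\le e^{\Lambda i}\qquad\text{for all }i .
\end{equation}
This event does not involve $y$. Fix an $\Omega$ that satisfies it, fix any $y$ as above, and take expectations over the procedure for $y$. By \eqref{eq:change}, \eqref{eq:good-marks}, and Jensen's inequality,
\[
\E|\Omega_i\cap\cD_i|\ge\E\big[p_i|\cD_i|/2-\kappa_i\big]-\Lambda i .
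\]
Multiply by $b_i$ and sum over $i$. By~\eqref{eq:D-large}, the main term is at least $\beta\eta J\lambda/4=2\sigma\lambda$. By (a), (b), and~\eqref{eq:geometric-sums}, every outcome satisfies
\[
\sum_ib_i(\kappa_i+\Lambda i)\le\Big(\frac{2\log(2/\zeta)}{\Lambda}+\frac8{\Lambda^2}+16\tau+\frac2\Lambda\Big)\lambda\le\sigma\lambda .
\]
Since $\cD_i\subseteq B_i$, we get $\E\score(\bB)\ge\sigma\lambda$. Some outcome attains this score.
\end{proof}

We must also show that an unrelated $y$ rarely has a test of high score. This can fail if many vertices have nearly the same features, since $y$ may then guess the planted marks. The next lemma identifies this situation so that we can remove it in advance. For nonempty $Z\subseteq L$ let
\[
K(Z):=\{f\in\cF:|Z\cap S_f|\ge e^{-h(f)/2}|Z|\}.
\]
Given $\bB\in\mathfrak B_y$, take sets $G_i\subseteq B_i$ with $\sum_ib_i|G_i|\le2\lambda/\Lambda^2$. Let $Z(G_{\le i})$ be the set of $x\in L$ that lie in $S_f$ for every $f\in G_1\cup\dots\cup G_i$. If all these sets are nonempty, we call
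\[
\cK:=\bigcup_iK(Z(G_{\le i}))
\]
a \emph{container} of $y$. It is \emph{heavy} for $x$ if $|F_x\cap\cK|\ge\eta m/64$.

\begin{lemma}[Containers]\label{lem:container}
\leavevmode
\begin{enumerate}[(i)]
\item A typical $y$ has at most $n^{2\delta}$ containers, and they can be listed in polynomial time.
\item Every container $\cK$ satisfies $\sum_{f\in\cK}|T_f|\le n/\lambda$.
\item Fix $x\in L$ and let $\Omega\sim\mathbb P_x$. With probability at least $1-2e^{-\Lambda}$, every $y$ that has a test $\bB$ with $\score(\bB\cap F_x)\ge\sigma\lambda/2$ has a container that is heavy for $x$.
\end{enumerate}
\end{lemma}

The proof is a compression argument similar to the one above. It is given in Appendix~\ref{app:container}.

\subsection{Proof of Theorem~\ref{thm:geometric}}\label{subsec:proof-geometric}

\begin{proof}[Proof of Proposition~\ref{prop:rounding}]
Discard the atypical vertices of $R$. Deleting features from the system keeps the remaining vertices typical.

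\emph{Removing popular containers.} Suppose some container $\cK$ of a remaining $y$ is heavy for at least $n^{-3\delta}|L_1|$ vertices of $L_1$. Replace $L_1$ by the set of these vertices, delete the features of $\cK$ from the system, and discard $\bigcup_{f\in\cK}T_f$ from $R$. Recompute all tests and containers for the new system, and repeat for as long as possible.

Each repetition deletes at least $\eta m/64$ features of every vertex that stays in $L_1$. So there are at most $64/\eta$ repetitions, and for large $\Lambda$ we end with $|L_1|\ge n^{1-\eps/4}$. By Lemma~\ref{lem:container}(ii), the set $R_1$ of vertices that remain in $R$ has size $(1-o(1))n$. The overlap of any pair $(x,y)$ with $y\in R_1$ is unchanged. By Lemma~\ref{lem:container}(i), for each $y\in R_1$,
\begin{equation}\label{eq:unpopular}
\Pr_{x\in L_1}[\text{some container of }y\text{ is heavy for }x]\le n^{-\delta}.
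\end{equation}

\emph{The rounding.} Choose $x_0\in L_1$ uniformly, draw $\Omega\sim\mathbb P_{x_0}$, and output
\begin{align*}
T&:=\{y\in R_1:\score(\bB)<\sigma\lambda\text{ for all }\bB\in\mathfrak B_y\},\\
S&:=\{x\in L_1:\text{every }y\in T\text{ has overlap less than }\eta m\text{ with }x\}.
\end{align*}
Both sets are functions of $\Omega$, and they have the required overlap property. It remains to bound their sizes.

\emph{The size of $T$.} Fix $y\in R_1$ and $\bB\in\mathfrak B_y$. Given $x_0$, the marks outside $F_{x_0}$ follow the null law. Using $mp_i\le\lambda$ and $e^{-b_i/4}\le\lambda^{-2}$,
\[
\E\exp\big(\score(\bB\setminus F_{x_0})/2\big)\le\exp\Big(\sum_i|B_i|p_ie^{-b_i/2}\Big)\le\exp\Big(\sum_i\lambda e^{-b_i/4}\Big)\le e .
\]
By Lemma~\ref{lem:count}, the probability that some $\bB\in\mathfrak B_y$ has $\score(\bB\setminus F_{x_0})\ge\sigma\lambda/2$ is at most $en^{\delta-\sigma/4}=o(1)$. By Lemma~\ref{lem:container}(iii) and~\eqref{eq:unpopular}, the probability that some $\bB\in\mathfrak B_y$ has $\score(\bB\cap F_{x_0})\ge\sigma\lambda/2$ is at most $2e^{-\Lambda}+n^{-\delta}$. So $\Pr[y\notin T]\le\eps/40$. By Markov's inequality, $|R_1\setminus T|\le\eps n/4$ with probability at least $9/10$, and in that case $|T|\ge(1-\eps/2)n$.

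\emph{The size of $S$.} Let $\mathcal A_x$ be the set of markings for which $x\in S$ and $\score(F_x)\le\eps\lambda/4$. The event in Lemma~\ref{lem:detection} implies $x\in S$. With~\eqref{eq:planting} and Markov's inequality, this gives $\mathbb P_x(\mathcal A_x)\ge4/5$ for every $x\in L_1$. A marking belongs to $\mathcal A_x$ for at most $|S|$ vertices $x$. So the first part of~\eqref{eq:planting} gives
\begin{align*}
\Pr\big[\Omega\in\mathcal A_{x_0},\ |S|<n^{1-\eps}\big]
&=\frac1{|L_1|}\sum_{\Omega:\,|S|<n^{1-\eps}}\ \sum_{x:\,\Omega\in\mathcal A_x}\mathbb P_x(\Omega)\\
&\le\frac{n^{1-\eps}\,n^{\eps/4}}{|L_1|}=o(1).
\end{align*}

Thus both size bounds hold with probability at least $1/2$, and independent repetitions succeed with high probability. The system has at most $mn$ features, so every step takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric}]
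Take $\eta$ from Section~\ref{sec:features}, then $\gamma$ and $M$ from Proposition~\ref{prop:rounding}, and then $C$ from Lemma~\ref{lem:one-feature}. Lemma~\ref{lem:system} gives a system and sets $L',R'$. Apply Proposition~\ref{prop:rounding} with $L_1:=L_0\setminus L'$ to obtain $S$ and $T$. Then $|T\setminus R'|\ge(1-\eps)n$. Every pair in $S\times(T\setminus R')$ has overlap less than $\eta m$, so it is not an edge of $\Gamma$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:container}}\label{app:container}

\begin{proof}
(i) There are at most $n^\delta$ tests and $n^{o(1)}$ choices for the sizes $|G_i|$. Since $|B_i|\le e^{b_i}$, there are then at most $\exp(\sum_ib_i|G_i|)\le n^{2/\Lambda^2}$ choices for the sets $G_i$.

(ii) We have $\sum_{f\in K(Z)}e^{-h(f)/2}\le\sum_f|Z\cap S_f|/|Z|\le m$. Hence
\[
\sum_{f\in K(Z)}|T_f|=n\sum_{f\in K(Z)}e^{-h(f)}\le nm\lambda^{-M/2}.
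\]
A container is a union of at most $\log\lambda$ such sets, and $M$ is large.

(iii) Write $m_j:=|F_{x,j}|$. For sets $G_j\subseteq F_{x,j}$, $j\le i$, put
\[
\cC_i(G):=F_{x,i}\cap K(Z(G_{\le i})),\qquad |G_{\le i}|:=\sum_{j\le i}|G_j| .
\]
Define
\[
\Upsilon_i:=\sum_{G_1,\dots,G_i}\mathbf 1[G_j\subseteq\Omega_j\text{ for all }j\le i]\;\Lambda^{-|G_{\le i}|}\exp\Big(|(\Omega_i\cap\cC_i(G))\setminus G_i|-2p_i|\cC_i(G)|\Big).
\]
In each term the indicator is independent of the exponential, and the exponential has mean at most $1$ because $e-1\le2$. Therefore
\[
\E\Upsilon_i\le\prod_{j\le i}(1+p_j/\Lambda)^{m_j}\le\exp\Big(\frac1\Lambda\sum_{j\le i}p_jm_j\Big).
\]
By Markov's inequality, with probability at least $1-2e^{-\Lambda}$ each $\Upsilon_i$ is at most $e^{\Lambda i}$ times this bound. On that event, for all $i$ and all choices of $G_j\subseteq\Omega_j\cap F_{x,j}$,
\begin{equation}\label{eq:compression}
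|\Omega_i\cap\cC_i(G)|\le2p_i|\cC_i(G)|+|G_i|+|G_{\le i}|\log\Lambda+\frac1\Lambda\sum_{j\le i}p_jm_j+\Lambda i .
\end{equation}

Now suppose $\bB\in\mathfrak B_y$ has $\score(\bB\cap F_x)\ge\sigma\lambda/2$. Start with $Z=L$ and treat the scales in increasing order. At scale $i$, while some $f\in\Omega_i\cap B_i\cap F_x$ lies outside $K(Z)$, add it to $G_i$ and replace $Z$ by $Z\cap S_f$. The set $Z$ always contains $x$, and each step shrinks it by a factor of at least $e^{h(f)/2}\ge e^{\Lambda^2b_i/2}$. So $\sum_ib_i|G_i|\le2\lambda/\Lambda^2$, and the $G_i$ define a container $\cK$ of $y$.

By the stopping rule, $\Omega_i\cap B_i\cap F_x\subseteq\cC_i(G)$ for every $i$. Multiply~\eqref{eq:compression} by $b_i$ and sum over $i$. Using~\eqref{eq:geometric-sums} and $\sum_jb_jp_jm_j\le\beta J\lambda$, we get
\[
\frac{\sigma\lambda}2\le\frac{2\beta\lambda}m\sum_i|\cC_i(G)|+\Big(\frac{2(1+2\log\Lambda)}{\Lambda^2}+\frac{2\beta J}\Lambda+\frac2\Lambda\Big)\lambda .
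\]
The last term is at most $\sigma\lambda/4$ for large $\Lambda$. Hence $\sum_i|\cC_i(G)|\ge\sigma m/(8\beta)=\eta Jm/64$. Each $\cC_i(G)$ is contained in $F_x\cap\cK$, and a feature is active at only $J$ scales. So $|F_x\cap\cK|\ge\eta m/64$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:coloring}}\label{app:main}

In this appendix, $C_0$ is the constant of Theorem~\ref{thm:geometric} for the parameter $\eps_0:=\eps^2/64$, and $r:=\lceil\eps^{-2}(\log n)^{C_0+1}\rceil$. We write $\bar\xi_v:=\pE\xi_v$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let the sides of the graph be $L$ and $R$. Introduce a Boolean variable for each vertex, with the constraints
\[
\xi_x\xi_y=0\quad\text{for every edge }xy,\qquad\sum_{x\in L}\xi_x\ge\eps n,\qquad\sum_{y\in R}\xi_y\ge t .
\]
Let $t$ be the largest integer for which the degree-$(2r+4)$ relaxation is feasible. Then $t\ge|B|$, and a solution is found in time $n^{O(r)}$.

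Apply Lemma~\ref{lem:pinning} to the variables of $L$. Let $u_x$ and $w_y$ be Gram vectors of the resulting covariance matrix. They satisfy~\eqref{eq:hypothesis} with $C=C_0$. Put
\[
L_0:=\{x\in L:\bar\xi_x\ge\eps/2\},\qquad R_0:=\{y\in R:\bar\xi_y\ge\eps/2\}.
\]
The size constraints still hold after conditioning, so $|L_0|\ge\eps n/2$ and $|R_0|\ge t-\eps n/2$. Every edge between $L_0$ and $R_0$ has $|\ip{u_x}{w_y}|=\bar\xi_x\bar\xi_y\ge\eps^2/4\ge\eps_0$.

Let $S\subseteq L_0$ and $T\subseteq R$ be given by Theorem~\ref{thm:geometric} with parameter $\eps_0$. Then $(S,T\cap R_0)$ is a hole, $|S|\ge n^{1-\eps}$, and $|T\cap R_0|\ge t-\eps n/2-\eps_0n\ge|B|-\eps n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coloring}]
(i) Apply Theorem~\ref{thm:main} with parameter $\eps/2$ to the bipartite double cover of $G$. An independent set $A$ gives the hole $(A,A)$ there. Shrink the resulting $S$ to $\lceil n^{1-\eps}\rceil$ vertices and remove these vertices from $T$.

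For (ii) and (iii), the relaxation has Boolean variables $\xi_{x,c}$ for $x\in V(G)$ and $c\in\{1,\dots,k\}$. Its constraints are $\sum_c\xi_{x,c}=1$ for each vertex, and $\xi_{x,c}\xi_{y,c}=0$ for each edge and color. Given a solution of degree $2r+4$, apply Lemma~\ref{lem:pinning} to all $kn$ variables. For each color $c$, the covariance vectors of the $\xi_{x,c}$ then have average squared inner product at most $k^2/r\le(\log n)^{-C_0}$. So Theorem~\ref{thm:geometric} applies with parameter $\eps_0$, using these vectors on both sides.

(ii) Let $U:=\{x:\bar\xi_{x,1}<\eps/8\}$. Suppose first that $|U|<\eps n/2$. Apply Theorem~\ref{thm:geometric} to color $1$ with $L_0:=V(G)\setminus U$. An edge with both ends outside $U$ has covariance at least $\eps_0$ in absolute value. So $N(S)\subseteq U\cup(V(G)\setminus T)$, and this set has at most $\eps n$ vertices.

Suppose instead that $|U|\ge\eps n/2$. Then for some $c\in\{2,3\}$, a set $U'$ of at least $\eps n/4$ vertices has $\bar\xi_{x,c}\ge1/2-\eps/16$. Let $v_x$ be unit vectors with $\ip{v_x}{v_y}=\pE[(2\xi_{x,c}-1)(2\xi_{y,c}-1)]$. An edge inside $U'$ has
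\[
\ip{v_x}{v_y}=1-2\bar\xi_{x,c}-2\bar\xi_{y,c}\le-1+\eps/4,\qquad\text{so}\qquad\|v_x+v_y\|^2\le\eps/2 .
\]
Following~\cite{KMS98}, draw a standard Gaussian vector $g$ and select the $x\in U'$ with $\ip g{v_x}\ge\sqrt{\eps\log n}$. The expected number selected is at least $n^{1-\eps/2-o(1)}$, so at least $n^{1-\eps}$ are selected with probability at least $1/n$. Both ends of a given edge are selected with probability at most $\exp(-4\eps\log n/\eps)=n^{-4}$. So some edge is selected with probability at most $n^{-2}$, and polynomially many trials find an independent set of size at least $n^{1-\eps}$.

(iii) Suppose the relaxation is feasible. After conditioning, some color $c$ has $\sum_x\bar\xi_{x,c}\ge n/k\ge\eps n$. So $L_0:=\{x:\bar\xi_{x,c}\ge\eps/2\}$ has at least $\eps n/2$ vertices. As in the proof of Theorem~\ref{thm:main}, Theorem~\ref{thm:geometric} gives a hole $(S,T\cap L_0)$ with $|S|\ge n^{1-\eps}$ and $|T\cap L_0|\ge\eps n/4$. Making the two sets disjoint as in (i) contradicts the assumption on $G$.
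\end{proof}

\end{document}
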